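\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{remarks}{Remarks}

\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\fka}{\mathfrak{a}}
\newcommand{\fkc}{\mathfrak{c}}
\newcommand{\fkh}{\mathfrak{h}}
\newcommand{\fkl}{\mathfrak{l}}
\newcommand{\fkm}{\mathfrak{m}}
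\newcommand{\fkn}{\mathfrak{n}}
\newcommand{\fkp}{\mathfrak{p}}
\newcommand{\fkr}{\mathfrak{r}}
\newcommand{\fks}{\mathfrak{s}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Supercharacters, invariant subspaces, and the\\ exact range of Kirillov's orbit method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kirillov conjectured that the irreducible characters of the group of unipotent uppertriangular $n\times n$ matrices over a finite field of characteristic $p$ are Fourier transforms of coadjoint orbits. We prove that, in exponential coordinates, this holds if and only if $n\leq 6p$. The number six comes from the classification of invariant subspaces of nilpotent operators. We also determine the field of character values for every $n$ and every finite field. For large $n$, we show that even a weak form of the orbit method fails, and that in characteristic two there are characters of Schur index two.
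\end{abstract}

\section{Introduction}

When a general principle meets a counterexample, one wants to know exactly where it stops being true. Kirillov's orbit method, which matches the irreducible representations of a nilpotent Lie group with its coadjoint orbits, is such a principle. Kirillov proposed that it also governs the finite groups of uppertriangular matrices \cite{Ki}, and Isaacs and Karagueuzian found that it does not always do so \cite{IK98}. A coarser version, the supercharacter theory of Andr\'e and Yan, is always valid, and it has the Hopf algebra of symmetric functions in noncommuting variables behind it \cite{AAB}. This paper finds the precise range in which the orbit method splits the supercharacters into irreducible characters, and describes what goes wrong outside that range.

\subsection{Uppertriangular matrices}

Let $q$ be a power of the prime $p$. Write $\fkn_n$ for the algebra of strictly uppertriangular $n\times n$ matrices over $\FF_q$, and $\UT_n(q)=1+\fkn_n$. The orbits of $\UT_n(q)$ acting by conjugation on the dual space $\fkn_n^*$ are the \emph{coadjoint orbits}. For $n=3$, there are $q^2$ fixed points and $q-1$ orbits of size $q^2$. They match the $q^2$ linear characters and the $q-1$ irreducible characters of degree $q$.

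To turn an orbit into a function on the group we need coordinates. Any power series $E(t)\in 1+t+t^2\FF_q[[t]]$ gives a bijection $\fkn_n\rightarrow\UT_n(q)$. The two usual choices are
$$E(t)=1+t\qquad\text{and}\qquad \Exp(t)=1+t+\frac{t^2}{2!}+\cdots+\frac{t^{p-1}}{(p-1)!}.$$
Let $k(E)$ be the largest $k\leq p$ for which $E\equiv\Exp \pmod{t^k}$, so that $k(1+t)=2$ and $k(\Exp)=p$. Choose a nontrivial additive character $\vartheta$ of $\FF_q$. The \emph{Kirillov function} of an orbit $O$ is given by
\begin{equation}\label{Kirillov}
\psi_O(E(x))=\frac{1}{\sqrt{|O|}}\sum_{f\in O}\vartheta(f(x)).
\end{equation}
The question is whether these functions are the irreducible characters.

For $E=\Exp$, Kazhdan \cite{Ka} proved that they are when $n\leq p$, and Sangroniz \cite{Sa} extended this to $n<2p$. Computer calculations settle the case $n\leq 12$ \cite{IK05,Ev,Ma11}. In the other direction, Marberg \cite{Ma12} constructed counterexamples for $E=\Exp$ when $n>6p$, and for $E=1+t$ when $n>12$. Our main result closes the gap.

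\medskip

\noindent\textbf{Theorem \ref{Main}.} \emph{The Kirillov functions are the irreducible characters of $\UT_n(q)$ if and only if $n\leq 6k(E)$. In particular, the orbit method holds in exponential coordinates if and only if $n\leq 6p$.}

\medskip

The proof uses no computer calculation. It also gives a result for every $n$ and $q$. Write $\zeta_r=e^{2\pi i/r}$.

\medskip

\noindent\textbf{Theorem \ref{Field}.} \emph{Let $n\geq 2$, and let $r$ be the smallest of $p,p^2,p^3,\ldots$ with $n\leq 6r$. The character values of $\UT_n(q)$ generate the field $\QQ(\zeta_r)$, and every complex representation can be realized over this field.}

\medskip

Thus, for even $q$ the fields are
$$\begin{array}{|c|c|c|c|c|}\hline
n & 2,\ldots,12 & 13,\ldots,24 & 25,\ldots,48 & 49,\ldots,96\\ \hline
\text{Field} & \QQ & \QQ(\zeta_4) & \QQ(\zeta_8) & \QQ(\zeta_{16})\\ \hline
\end{array}$$

One might hope to repair (\ref{Kirillov}) for $n>6p$ by allowing more roots of unity. Theorem \ref{Universal} limits any such repair. It shows that the constituents of a single supercharacter can reproduce the representation theory of an arbitrary algebra group. As a consequence, for large $n$ no bijection between orbits and characters gives both the expected degrees and the expected behavior under restriction (Corollary \ref{NoRepair}).

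\subsection{Invariant subspaces of nilpotent operators}

Consider a vector space with an operator $t$ satisfying $t^m=0$, together with a $t$-invariant subspace. The classification of such pairs is finite for $m\leq 5$, tame for $m=6$, and wild for $m\geq 7$. Ringel and Schmidmeier \cite{RS} showed that for $m\leq 6$ every pair admits a grading.

The connection with $\UT_n(q)$ is as follows. If $n\leq 6k$, cut an $n\times n$ matrix into six blocks of size at most $k$. A product of $k$ elements of $\fkn_n$ vanishes on the diagonal blocks. The theorem of Ringel and Schmidmeier implies that any $f\in\fkn_n^*$ is homogeneous on such products for some grading. This grading need not respect the order of the rows inside a block, but we show that it can be chosen so that this does no harm. One case of the resulting statement is that
$$x^k\in[\fkn_n,x]\qquad\text{for all $x\in\fkn_n$, when $k\geq 2$ and $n\leq 6k$}.$$

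The general statement, Proposition \ref{Vanishing}, is the main new ingredient of the paper. It bounds the nilpotency of the algebras left over at the end of Marberg's reduction \cite{Ma11}, and it gives the positive halves of both theorems above. The negative halves are essentially due to Marberg \cite{Ma12}, and we include a short proof of them that works for every $E$.

Section 2 reviews algebra groups (\ref{BackAlg}), polarizations (\ref{BackPol}), Marberg's reduction (\ref{BackRed}), and invariant subspaces (\ref{BackInv}). Section 3 proves Theorem \ref{Main}, and Section 4 treats larger $n$. The appendix lists some remaining problems.

\section{Background}

\subsection{Algebra groups and supercharacters}\label{BackAlg}

An \emph{algebra group} is a group $G=1+J$, where $J$ is a finite-dimensional nilpotent associative $\FF_q$-algebra. It acts on $J^*$ by $(g\cdot f)(x)=f(g^{-1}xg)$. We write $\fkh^\circ\subseteq J^*$ for the annihilator of a subspace $\fkh\subseteq J$.

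Each $f\in J^*$ defines an alternating form
$$\omega_f(x,y)=f(xy-yx).$$
The stabilizer of $f$ is $1+\rad(\omega_f)$, so the size of each orbit is an even power of $q$. A finite group acting linearly on a finite vector space has as many orbits on the dual space as on the space itself. Hence the number of coadjoint orbits equals the number of conjugacy classes, and the functions (\ref{Kirillov}) are an orthonormal basis of the class functions.

The supercharacters are obtained by summing over two-sided orbits instead \cite{An,Ya,DI}. If $GfG$ denotes the set of functionals $x\mapsto f(gxh)$ with $g,h\in G$, then
\begin{equation}\label{Super}
\chi^f(1+x)=\frac{\chi^f(1)}{|GfG|}\sum_{f'\in GfG}\vartheta(f'(x)).
\end{equation}
Whenever $\fkh$ is a subalgebra with $f(\fkh^2)=0$, the formula
$$\theta_f(1+x)=\vartheta(f(x))$$
defines a linear character of $1+\fkh$. The supercharacter $\chi^f$ is induced from $\theta_f$ for the subalgebra $\fkh=\{y\mid f(Jy)=0\}$.

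\subsection{Polarizations}\label{BackPol}

A \emph{polarization} of $f$ is a subalgebra of $J$ that is a maximal isotropic subspace for $\omega_f$. The following facts are standard; see \cite{Ka,Sa,BD}.

\begin{proposition}\label{Polar}
Let $f$ lie in the coadjoint orbit $O$.
\begin{enumerate}
\item[(a)] The functional $f$ has a polarization.
\item[(b)] If some polarization $\fkh$ satisfies $f(\fkh^{k(E)})=0$, then $\psi_O$ is an irreducible character.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We use Vergne's construction. Choose two-sided ideals $0=\fka_0\subset\fka_1\subset\cdots\subset J$ with $\dim\fka_i=i$, and let $\fkr_i$ be the radical of $\omega_f$ on $\fka_i$. As for any alternating form and any complete flag, $\fkh=\sum_i\fkr_i$ is maximal isotropic. Let $x\in\fkr_i$, $y\in\fkr_j$ and $m=\min(i,j)$. Then $xy\in\fka_m$, and
$$f(xyb)=f(ybx)=f(bxy)\qquad\text{for all } b\in\fka_m.$$
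Thus $xy\in\fkr_m$, and $\fkh$ is a subalgebra.

(b) Put $k=k(E)$ and $H=1+\fkh$. Since $k\leq p$, the Campbell--Hausdorff formula holds for $E$ modulo $\fkh^k$. Since $f$ vanishes on $[\fkh,\fkh]+\fkh^k$, the function $\eta(E(x))=\vartheta(f(x))$ is a linear character of $H$.

The orbit $H\cdot f$ lies in $f+\fkh^\circ$ and has size $|\fkh|/|\rad(\omega_f)|=|J/\fkh|$. It is therefore all of $f+\fkh^\circ$, and $|\fkh^\circ|=\sqrt{|O|}$. The extension of $\eta$ by zero is the average of the functions $E(x)\mapsto\vartheta(f'(x))$ over $f'\in f+\fkh^\circ$. Averaging over conjugation by $G$ gives $\Ind_H^G(\eta)=\psi_O$. This character has norm one.
\end{proof}

\subsection{Marberg's reduction}\label{BackRed}

The subalgebras in this section were introduced by Marberg \cite{Ma11}. We describe them by paths, and include proofs of the properties we need.

Fix $f\in J^*$. For $x,x'\in J$, write
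$$x\rightarrow x'\qquad\text{if}\qquad f(bx)=f(x'b)\quad\text{for all } b\in J.$$
This relation is linear. If $x\rightarrow x'$ and $y\rightarrow y'$, then
\begin{equation}\label{Mult}
xy\rightarrow x'y'\qquad\text{and}\qquad f(xy)=f(y'x)=f(x'y').
\end{equation}
Let $\fks_j$ be the set of starting points of paths with $j$ arrows. Let $\fkl_j$ be the set of starting points of such paths that end at $0$. Then
$$0=\fkl_0\subseteq\fkl_1\subseteq\fkl_2\subseteq\cdots\subseteq\fks_2\subseteq\fks_1\subseteq\fks_0=J,$$
and we claim that
\begin{equation}\label{Dual}
\fks_j=\{x\mid f(\fkl_jx)=0\},\qquad \fkl_{j+1}=\{y\mid f(\fks_jy)=0\}.
\end{equation}
Indeed, let $W$ be a subspace and $W'=\{b\mid f(Wb)=0\}$. There is an arrow from $x$ into $W$ exactly when the functional $b\mapsto f(bx)$ vanishes on $W'$. Taking $W=\fkl_j$ and $W=\fks_j$ alternately proves (\ref{Dual}) by induction.

Both chains are constant for $j>\dim J$, and we call their limits $\fkl_\infty$ and $\fks_\infty$. Every element of $\fks_\infty$ has an arrow to an element of $\fks_\infty$.

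\begin{proposition}\label{Reduction}
Let $j\geq 1$, $\fkl=\fkl_j$ and $\fks=\fks_j$.
\begin{enumerate}
\item[(a)] The space $\fks$ is a subalgebra, $\fkl$ is an ideal of $\fks$, and $f(\fks\fkl)=f(\fkl\fks)=0$.
\item[(b)] The orthogonal complement of $\fkl$ for $\omega_f$ is $\fks$.
\item[(c)] Every element of $f+\fkl^\circ$ gives the same $\fkl$ and $\fks$. As $f$ varies, these cosets partition $J^*$. The group $G$ permutes them, and the stabilizer of $f+\fkl^\circ$ is $1+\fks$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) This follows from (\ref{Mult}) and (\ref{Dual}).

(b) By (a), $\fks$ is orthogonal to $\fkl$. Conversely, suppose that $x$ is orthogonal to $\fkl$ and lies in $\fks_{i-1}$, where $i\leq j$. Then $f(\fkl_ix)=f(x\fkl_i)=0$, so $x\in\fks_i$. By induction, $x\in\fks$.

(c) By (\ref{Dual}), the elements of $f+\fkl^\circ$ are the functionals $y\mapsto f(gy)$ with $g\in 1+\fks_{j-1}$. For $1\leq i\leq j$, such a $g$ satisfies $g\fks_{i-1}=\fks_{i-1}$ and, by (\ref{Dual}), $g\fkl_i=\fkl_i$. So the recursion (\ref{Dual}) gives the same $\fkl_i$ and $\fks_i$, for $i\leq j$, throughout the coset. Hence the cosets form a partition, which $G$ preserves.

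By (a), $1+\fks$ stabilizes $f+\fkl^\circ$. Conversely, an element $g$ of the stabilizer normalizes each $\fkl_i$ with $i\leq j$ and fixes $f|_\fkl$. Suppose that $g-1\in\fks_{i-1}$. For $y\in\fkl_i$ and $y'=g^{-1}yg$, we have
$$f(yg)=f(gy')=f(y')=f(y).$$
Thus $f(\fkl_i(g-1))=0$, and $g-1\in\fks_i$. By induction, $g\in 1+\fks$.
\end{proof}

Put $L=1+\fkl$ and $S=1+\fks$. The idempotent of the linear character $\theta_f$ of $L$ is
$$e_f=\frac{1}{|L|}\sum_{y\in\fkl}\vartheta(-f(y))\,(1+y)=\frac{1}{|G|}\sum_{f'\in f+\fkl^\circ}\ \sum_{x\in J}\vartheta(-f'(x))\,(1+x).$$
For fixed $j$, the sum of these idempotents over the distinct cosets is $1$. They are self-adjoint, so they are mutually orthogonal. By (c), they therefore split each $G$-module into a system of imprimitivity. This has two consequences. First, every irreducible $G$-module $M$ satisfies
\begin{equation}\label{Clifford}
M\cong\Ind_S^G(e_fM)\qquad\text{for any $f$ with $e_fM\neq 0$}.
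\end{equation}
Second, the two-sided ideal of $\QQ(\zeta_p)G$ generated by $e_f$ is isomorphic to
\begin{equation}\label{Block}
\Mat_N\big(e_f\,\QQ(\zeta_p)S\big),\qquad\text{where } N=|G:S|.
\end{equation}

\subsection{The category $\cS(6)$}\label{BackInv}

Let $\KK$ be an algebraic closure of $\FF_q$. The objects of $\cS(m)$ are pairs $M'\subseteq M$ of finite-dimensional $\KK[t]/(t^m)$-modules. Ringel and Schmidmeier classify the objects of $\cS(6)$ by showing that the covering functor from graded pairs is dense. We use only the following form of their result.

\begin{theorem}[\cite{RS}]\label{Gradable}
For every pair $M'\subseteq M$ in $\cS(6)$, there is a $\ZZ$-grading of $M$ for which $t$ has degree one and $M'$ is a graded subspace.
\end{theorem}

\section{The orbit method for $\UT_n(q)$}

We first use Theorem \ref{Gradable} to show that $f(\fks_\infty^k)=0$ when $n\leq 6k$. We then construct an obstruction in size $6k+1$ and deduce the main theorem.

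\subsection{Matrices with six blocks}

Fix $k\geq 2$, $n\leq 6k$ and $f\in\fkn_n^*$, and extend $f$ linearly over $\KK$. For $0\leq i\leq 6$, let $V_i$ be the span of the first $\min(ik,n)$ standard basis vectors of $V=\KK^n$. Define
$$\fkp=\{y\in\End(V)\mid yV_i\subseteq V_i\text{ for all }i\},\qquad \fkm=\{z\in\End(V)\mid zV_i\subseteq V_{i-1}\text{ for all }i\geq 1\}.$$
Then $\fkm$ is an ideal of $\fkp$, and
$$\fkn_n^k\subseteq\fkm\subseteq\fkn_n\otimes\KK\subseteq\fkp.$$
Let $P$ be the group of units of $\fkp$. The relation between $P$-orbits on $\fkm$ and invariant subspaces used in the next proof is known; see \cite{HR,RZ}.

\begin{proposition}\label{Conical}
For every $\tau\in\KK^\times$, there is $g\in P$ such that $f(gzg^{-1})=\tau f(z)$ for all $z\in\fkm$.
\end{proposition}

\begin{proof}
We first show that each $z\in\fkm$ is $P$-conjugate to $\tau z$. Define
$$M=\bigoplus_{i=1}^6\KK[t]/(t^i)\otimes V_i,\qquad \rho:M\longrightarrow V,\qquad \rho(t^j\otimes v)=z^jv.$$
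The map $\rho$ is surjective, $\rho t=z\rho$, and $\rho(\ker t^i)=V_i$ for each $i$. Grade the pair $\ker\rho\subseteq M$ by Theorem \ref{Gradable}, and let $\gamma$ act by $\tau^a$ in degree $a$. Then $\gamma t\gamma^{-1}=\tau t$, and $\gamma$ preserves $\ker\rho$ and each $\ker t^i$. So $\gamma$ induces an element of $P$ that conjugates $z$ to $\tau z$.

Now let $\FF$ be a finite extension of $\FF_q$ containing $\tau$. The centralizer of $z$ in $P$ is the unit group of an algebra, so it is connected. By Lang's theorem, each $P(\FF)$-orbit on $\fkm(\FF)$ is stable under $\FF^\times$. The groups $P(\FF)$ and $P(\FF)\times\FF^\times$ thus have equally many orbits on $\fkm(\FF)$, and hence equally many on its dual. It follows that each $P(\FF)$-orbit on the dual is stable under $\FF^\times$.
\end{proof}

A \emph{grading for $f$} is a family $(\pi_a)_{a\in\ZZ}$ of orthogonal idempotents in $\fkp$ with sum $1$, such that
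\begin{equation}\label{Homogeneous}
f(z\pi_a)=f(\pi_{a+1}z)\qquad\text{for all $z\in\fkm$ and $a\in\ZZ$}.
\end{equation}
Equivalently, $f(\pi_b\fkm\pi_a)=0$ unless $b=a+1$. Define the algebra
$$\cE=\{y\in\fkp\mid f(yz)=f(zy)\text{ for all } z\in\fkm\}.$$
Given a grading, let $\cE_d$ be the set of $y\in\cE$ with $y\pi_a=\pi_{a+d}y$ for all $a$. Then $\cE_d\cE_{d'}\subseteq\cE_{d+d'}$.

\begin{proposition}\label{Grading}
There is a grading for $f$ such that $\cE_{-d}\cE_d\subseteq\rad(\cE_0)$ for all $d\neq 0$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{Conical} with $\tau$ of multiplicative order greater than $n$. The projections $\epsilon_\alpha$ onto the generalized eigenspaces of $g$ are polynomials in $g$, so they lie in $\fkp$. Conjugation by $g$ has the single eigenvalue $\beta/\alpha$ on $\epsilon_\beta\fkm\epsilon_\alpha$, so $f$ vanishes there unless $\beta=\tau\alpha$. Since $g$ has at most $n$ eigenvalues, they contain no cycle under multiplication by $\tau$. We may therefore give them integer degrees with $\deg(\tau\alpha)=\deg(\alpha)+1$ whenever both are eigenvalues. Summing the $\epsilon_\alpha$ of each degree gives a grading for $f$.

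Fix an irrational number $\delta$. Among all gradings for $f$, choose one that minimizes
\begin{equation}\label{Energy}
\sum_a(a-\delta)^2\,\mathrm{rank}(\pi_a).
\end{equation}
A minimum exists, because only finitely many sequences of ranks give a value below any fixed bound.

Let $\epsilon\in\cE_0$ be a nonzero idempotent, and let $\bar a(\epsilon)$ be the average degree of a homogeneous basis of $\epsilon V$. Since $\epsilon\in\cE$, we have
$$f(z\epsilon\pi_a)=f(\pi_{a+1}z\epsilon)=f(\epsilon\pi_{a+1}z),$$
and the same holds for $1-\epsilon$. So shifting all degrees on $\epsilon V$ by $\pm 1$, and leaving those on $(1-\epsilon)V$ alone, gives another grading for $f$. This changes (\ref{Energy}) by $\mathrm{rank}(\epsilon)\big(1\pm 2(\bar a(\epsilon)-\delta)\big)$. As $\delta$ is irrational, minimality implies
\begin{equation}\label{Centered}
|\bar a(\epsilon)-\delta|<1/2.
\end{equation}

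Now let $y\in\cE_d$ and $y'\in\cE_{-d}$ with $d\neq 0$, and suppose that $y'y$ is not nilpotent. Let $\epsilon$ and $\epsilon'$ be the Fitting projections onto the subspaces where $y'y$ and $yy'$ are invertible. They are nonzero idempotents of $\cE_0$, and $y$ maps $\epsilon V$ isomorphically onto $\epsilon'V$. Hence $\bar a(\epsilon')=\bar a(\epsilon)+d$, which contradicts (\ref{Centered}). So $\cE_{-d}\,y$ is a nil left ideal of $\cE_0$, and it lies in the radical.
\end{proof}

Fix such a grading. By (\ref{Mult}), the doubly infinite paths
$$w=(\cdots\rightarrow w_{-1}\rightarrow w_0\rightarrow w_1\rightarrow\cdots)$$
in $\fkn_n$ form a nilpotent algebra under termwise operations.

\begin{proposition}\label{Nilpotent}
If $w$ is a doubly infinite path, then $\pi_aw_s\pi_a$ is nilpotent for all $a,s\in\ZZ$.
\end{proposition}

\begin{proof}
Define
$$[w]_{d,s}=\sum_a\pi_{a+d}\,w_{s+a}\,\pi_a.$$
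For $z\in\fkm$, equation (\ref{Homogeneous}) and the arrow $w_{s+a}\rightarrow w_{s+a+1}$ give
\begin{align*}
f(z\pi_{a+d}w_{s+a}\pi_a)&=f(\pi_{a+1}z\pi_{a+d}w_{s+a})\\
&=f(w_{s+a+1}\pi_{a+1}z\pi_{a+d})=f(\pi_{a+d+1}w_{s+a+1}\pi_{a+1}z).
\end{align*}
Summing over $a$ shows that $[w]_{d,s}\in\cE_d$. For two paths $w$ and $w'$,
$$[ww']_{0,s}=\sum_{a,d}\pi_aw_{s+a}\pi_{a+d}w'_{s+a}\pi_a=\sum_d[w]_{-d,s-d}\,[w']_{d,s}.$$
By Proposition \ref{Grading}, the terms with $d\neq 0$ lie in $\rad(\cE_0)$. Thus $w\mapsto[w]_{0,s}$ is a homomorphism from a nilpotent algebra to $\cE_0/\rad(\cE_0)$. It follows that $[w]_{0,s}$ is nilpotent, and so is each of its direct summands $\pi_aw_{s+a}\pi_a$. Since $s$ is arbitrary, this proves the result.
\end{proof}

\begin{proposition}\label{Vanishing}
If $k\geq 2$ and $n\leq 6k$, then $f(\fks_\infty^k)=0$ for every $f\in\fkn_n^*$.
\end{proposition}

\begin{proof}
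Let $x_1,\ldots,x_k\in\fks_\infty$. Choose a function $\nu:\fks_\infty\rightarrow\fks_\infty$ with $x\rightarrow\nu(x)$ for all $x$. By (\ref{Mult}), replacing every $x_i$ by $\nu(x_i)$ does not change $f(x_1\cdots x_k)$. Since $\fks_\infty$ is finite, after enough replacements each $x_i$ is periodic under $\nu$. We may therefore assume that $x_i=x_{i,0}$ for a doubly infinite path $(x_{i,s})_{s\in\ZZ}$.

Put $z_s=x_{1,s}\cdots x_{k,s}$, which lies in $\fkm$. We claim that
\begin{equation}\label{Rotate}
f(\pi_az_s)=f(z_{s+1}\pi_a)\qquad\text{for all $a$ and $s$}.
\end{equation}
To prove this, we move the $k$ factors from the right end to the left end, one at a time. The step that moves the $i$th factor is
\begin{equation}\label{OneStep}
f(b\,x_{i,s})=f(x_{i,s+1}\,b),
\end{equation}
where
$$b=u\pi_av,\qquad u=x_{i+1,s+1}\cdots x_{k,s+1},\qquad v=x_{1,s}\cdots x_{i-1,s},$$
and an empty product is $1$. By the definition of an arrow, (\ref{OneStep}) holds if $b$ is strictly uppertriangular. Since $b\in\fkp$, we need only examine its diagonal blocks.

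Fix a diagonal block, and number its rows and columns from $1$. It has size at most $k$. In this block, $u$ is zero in the rows after the $i$th, because it is a product of $k-i$ strictly uppertriangular matrices. Similarly, $v$ is zero in the columns before the $i$th. So the block of $b$ is uppertriangular, and its only diagonal entry that can be nonzero is in position $(i,i)$. It is thus enough to show that the block has trace zero.

This trace equals the trace of the same block of $\pi_avu\pi_a$. The matrix $vu$ is a product of $k-1\geq 1$ terms of doubly infinite paths, so it is itself a term of such a path. By Proposition \ref{Nilpotent}, $\pi_avu\pi_a$ is nilpotent, and so its diagonal blocks have trace zero. This proves (\ref{OneStep}) and (\ref{Rotate}).

Combining (\ref{Rotate}) with (\ref{Homogeneous}) gives
$$f(\pi_az_0)=f(\pi_{a+1}z_1)=f(\pi_{a+2}z_2)=\cdots,$$
and these terms vanish because $\pi_{a+j}=0$ for large $j$. Summing over $a$ gives $f(z_0)=0$.
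\end{proof}

\begin{example}
If $f$ vanishes on $[\fkn_n,x]$, then $x\rightarrow x$, so $x\in\fks_\infty$ and $f(x^k)=0$. This proves the inclusion $x^k\in[\fkn_n,x]$ stated in the introduction.
\end{example}

\subsection{The threshold $n=6k$}

The next result shows that one additional row is enough to create an obstruction.

\begin{proposition}\label{Obstruction}
Let $k\geq 2$ and $n>6k$. There is $x\in\fkn_n$ with the following property. If $\sigma\in t+t^2\FF_q[[t]]$ and $\sigma(x)$ is $\UT_n(q)$-conjugate to $x$, then $\sigma\equiv t\pmod{t^{k+1}}$.
\end{proposition}

\begin{proof}
Taking an upper left corner is an algebra homomorphism on uppertriangular matrices, so we may assume that $n=6k+1$. Let $R=\FF_q[[t]]$, and consider the following $R$-lattices in $\FF_q((t))^2$:
\begin{align*}
\Lambda&=Re_1+Re_2, & T_1&=Re_2+t^k\Lambda, & T_2&=R(e_1+e_2)+t^k\Lambda,\\
\Lambda'&=Re_1+Rte_2, & T_3&=R(e_1+te_2)+t^k\Lambda', & T_4&=Re_1+t^k\Lambda'.
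\end{align*}
They form a chain
\begin{equation}\label{Chain}
t^{-k}T_1\supset\Lambda\supset T_2\supset t^k\Lambda\supset t^k\Lambda'\supset t^kT_3\supset t^{2k}\Lambda'\supset t^{2k}T_4,
\end{equation}
whose successive quotients have dimensions $k,k,k,1,k,k,k$. Up to scalars, the chain visits the four tips of the following tree in order.
$$\begin{tikzpicture}
\node (A) at (0,0) {$\Lambda$};
\node (B) at (1.6,0) {$\Lambda'$};
\node (C) at (-2,.8) {$T_1$};
\node (D) at (-2,-.8) {$T_2$};
\node (F) at (3.6,-.8) {$T_3$};
\node (G) at (3.6,.8) {$T_4$};
\draw (A) -- node[above] {$\scriptstyle 1$} (B);
\draw (A) -- node[above] {$\scriptstyle k$} (C);
\draw (A) -- node[below] {$\scriptstyle k$} (D);
\draw (B) -- node[below] {$\scriptstyle k$} (F);
\draw (B) -- node[above] {$\scriptstyle k$} (G);
\end{tikzpicture}$$
Refine (\ref{Chain}) to a composition series of the module $t^{-k}T_1/t^{2k}T_4$. Let $x\in\fkn_n$ be the matrix of multiplication by $t$ in an adapted basis.

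Suppose that $gx=\sigma(x)g$ with $g\in\UT_n(q)$. Then $g$ is semilinear for the substitution $t\mapsto\sigma(t)$. By lifting the images of an $R$-basis, we lift $g$ to a semilinear endomorphism $\tilde g$ of $t^{-k}T_1$, which we extend to $\FF_q((t))^2$. It maps each lattice of (\ref{Chain}) into itself. Since $\sigma(t)/t$ is a unit, it also maps $\Lambda$ and each $T_i$ into itself.

Write $\tilde ge_1=ae_1+ce_2$ and $\tilde ge_2=be_1+de_2$, with $a,b,c,d\in R$. The element $d$ is a unit, since $g$ is invertible on $t^k\Lambda/t^k\Lambda'$. The stability of $T_1$, $T_4$ and $T_2$ gives, in turn,
$$b\equiv 0\pmod{t^k},\qquad c\equiv 0\pmod{t^{k+1}},\qquad a\equiv d\pmod{t^k}.$$
The stability of $T_3$ gives $c+\sigma d\equiv t(a+\sigma b)\pmod{t^{k+1}}$. Hence $\sigma d\equiv td\pmod{t^{k+1}}$, and we may cancel $d$.
\end{proof}

Propositions \ref{Vanishing} and \ref{Obstruction} together give the main theorem.

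\begin{theorem}\label{Main}
The Kirillov functions (\ref{Kirillov}) are the irreducible characters of $\UT_n(q)$ if and only if $n\leq 6k(E)$.
\end{theorem}

\begin{proof}
Put $k=k(E)$. Suppose that $n\leq 6k$, and let $f\in O$. By Proposition \ref{Polar}(a), the restriction of $f$ to $\fks_\infty$ has a polarization $\fkh$. It contains $\fkl_\infty$, which lies in the radical of $\omega_f$ on $\fks_\infty$. By Proposition \ref{Reduction}(b), any element of $\fkn_n$ orthogonal to $\fkh$ lies in $\fks_\infty$, and hence in $\fkh$. So $\fkh$ is a polarization of $f$ in $\fkn_n$. Proposition \ref{Vanishing} gives $f(\fkh^k)=0$, and Proposition \ref{Polar}(b) shows that $\psi_O$ is an irreducible character. Since the $\psi_O$ are a basis of the class functions, every irreducible character occurs.

Conversely, suppose that the $\psi_O$ are the irreducible characters. Let $a$ be an integer prime to $p$, and apply the Galois automorphism that raises each $p$-power root of unity to the power $a$. It sends $\psi_O(E(x))$ to $\psi_O(E(x)^a)$, because $\psi_O$ is a character. It also sends it to $\psi_O(E(ax))$, by (\ref{Kirillov}). So $E(x)^a$ is conjugate to $E(ax)$. If $\sigma\in t+t^2\FF_q[[t]]$ is defined by
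$$E(a\sigma(t))=E(t)^a,$$
then $\sigma(x)$ is conjugate to $x$ for all $x\in\fkn_n$.

If $k=p$, take $a=1+p$. Then $\sigma\equiv t+t^p\pmod{t^{p+1}}$. If $k<p$, then $E(t)\equiv\Exp(t+ct^k)\pmod{t^{k+1}}$ for some $c\neq 0$. Take $a$ to be a primitive root modulo $p$. Then
$$\sigma\equiv t+c(1-a^{k-1})t^k\pmod{t^{k+1}},$$
and $a^{k-1}\neq 1$ in $\FF_p$. In both cases $\sigma\not\equiv t\pmod{t^{k+1}}$, so $n\leq 6k$ by Proposition \ref{Obstruction}.
\end{proof}

The Hopf algebra of \cite{AAB} has inflation as its product. Its coproduct is built from restriction to the subgroups $\UT_{A|A^c}(q)\cong\UT_{|A|}(q)\times\UT_{|A^c|}(q)$, for $A\subseteq\{1,\ldots,n\}$. Up to degree $6p$, we can now express its supercharacter basis and its restriction rule in terms of irreducible characters.

\begin{corollary}
Let $n\leq 6p$, $E=\Exp$ and $G=\UT_n(q)$.
\begin{enumerate}
\item[(a)] The decomposition of a supercharacter into irreducible characters is
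$$\chi^f=\frac{\chi^f(1)}{|GfG|}\sum_{O\subseteq GfG}\sqrt{|O|}\;\psi_O.$$
\item[(b)] If $O'$ is a coadjoint orbit of $H=\UT_{A|A^c}(q)=1+\fkh$, then $\psi_{O'}$ is irreducible, and its multiplicity in $\Res^G_H(\psi_O)$ is
$$\frac{\#\{f\in O\mid f|_\fkh\in O'\}}{\sqrt{|O|\,|O'|}}.$$
\end{enumerate}
\end{corollary}

\begin{proof}
The matrices $x$ and $E(x)-1$ lie in the same two-sided orbit, so (a) follows from (\ref{Super}). Part (b) follows from Theorem \ref{Main} and the orthogonality of the additive characters of $\fkh$.
\end{proof}

\section{Beyond the orbit method}

This section concerns arbitrary $n$. We first determine the field of character values. We then realize every algebra group inside the representation theory of some $\UT_n(q)$.

\subsection{The field of character values}

\begin{theorem}\label{Field}
Let $n\geq 2$, and let $r$ be the smallest of $p,p^2,p^3,\ldots$ with $n\leq 6r$. The character values of $\UT_n(q)$ generate $\QQ(\zeta_r)$, and every complex representation of $\UT_n(q)$ can be realized over $\QQ(\zeta_r)$.
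\end{theorem}

\begin{proof}
By (\ref{Clifford}), an irreducible module $M$ is induced from the module $e_fM$ of $1+\fks_\infty$, for some $f$. Let $x\in\fks_\infty$. Proposition \ref{Vanishing} with $k=r$ gives $f(x^r)=0$ and $f(\fks_\infty x^r)=0$. The second equation says that $x^r\in\fkl_\infty$. So $(1+x)^r=1+x^r$ acts on $e_fM$ by the scalar $\vartheta(f(x^r))=1$. Thus $1+\fks_\infty$ acts through a group of exponent dividing $r$. By Brauer's splitting field theorem, $e_fM$ can be realized over $\QQ(\zeta_r)$, and so can $M$.

Now suppose that the automorphism $\zeta_r\mapsto\zeta_r^a$ fixes all character values. Then every $g\in\UT_n(q)$ is conjugate to $g^a$. The linear characters show that $a\equiv 1\pmod p$. If $a\not\equiv 1\pmod r$, then $a=1+mk$, where $p\nmid m$ and $k$ is a power of $p$ with $p\leq k<r$. In that case $n>6k$ and
$$(1+t)^a-1\equiv t+mt^k\pmod{t^{k+1}},$$
which contradicts Proposition \ref{Obstruction}. So the automorphism is trivial.
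\end{proof}

\begin{remarks}\hfill
\begin{enumerate}
\item[(a)] The right side of (\ref{Kirillov}) always lies in $\QQ(\zeta_p)$. So for $n>6p$ the formula fails for every bijection $\fkn_n\rightarrow\UT_n(q)$, whether or not it comes from a power series.
\item[(b)] For even $q$ and $n\leq 12$, all representations are rational. This contains the computer-assisted theorem of \cite{IK05} that the representations of $\UT_n(2)$ are real for $n\leq 12$.
\end{enumerate}
\end{remarks}

\subsection{A realization of every algebra group}

Say that $J$ \emph{reduces to} a subalgebra $\fkc$ if $\fks_1=\fkl_1\oplus\fkc$ for some $f\in J^*$. Put $C=1+\fkc$ and $N=|J/\fks_1|$. Then $e_f\,\QQ(\zeta_p)S\cong\QQ(\zeta_p)C$. By (\ref{Clifford}), the constituents of the supercharacter $\chi^f$ correspond to the irreducible characters of $C$, with degrees multiplied by $N$. By (\ref{Block}), the algebra $\Mat_N(\QQ(\zeta_p)C)$ is a direct factor of $\QQ(\zeta_p)G$.

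Iterated stabilizers were used in \cite{HP,PS} to embed counting problems in pattern groups. The following theorem applies that idea to the representations themselves.

\begin{theorem}\label{Universal}
Let $J$ be a nilpotent $\FF_q$-algebra of dimension $d$ with $m$ generators, and let $n=4(d+1)(m+3)$. Then $\fkn_n$ reduces in two steps to an algebra isomorphic to $J$. In particular, $\QQ(\zeta_p)\UT_n(q)$ has a direct factor that is a matrix algebra over the group algebra of $1+J$. The irreducible characters of this factor are all constituents of one supercharacter.
\end{theorem}

\begin{proof}
We begin with a general reduction. Let $J_1\subseteq\End(W_1)$ and $J_2\subseteq\End(W_2)$ be nilpotent algebras, and let $w:W_1\rightarrow W_2$ be a surjective linear map. On the algebra
$$J_1*J_2=\left\{\begin{pmatrix}X&Z\\0&Y\end{pmatrix}\ \bigg|\ X\in J_1,\ Y\in J_2,\ Z\in\Hom(W_2,W_1)\right\},$$
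consider the functional $f=\tr(wZ)$. Then $f(x'x)=\tr(wX'Z)+\tr(YwZ')$, and (\ref{Dual}) gives
$$\fkl_1=\{\tr(wJ_1Z)=0,\ Y=0\},\qquad \fks_1=\{\tr(wJ_1Z)=0,\ Yw\in wJ_1\}.$$
Hence
\begin{equation}\label{Star}
J_1*J_2\quad\text{reduces to}\quad\{Y\in J_2\mid Yw\in wJ_1\}.
\end{equation}

For a complete flag $F$, let $\fkn(F)$ be the algebra of nilpotent operators preserving $F$. We next write $J$ as an intersection of such algebras. Let $A=\FF_q\oplus J$, and let $J$ act on $W=A\oplus A$ by left multiplication. Consider the $m+3$ submodules
$$A\oplus 0,\qquad 0\oplus A,\qquad \{(a,ab)\mid a\in A\},$$
where $b$ is $1$ or one of the $m$ generators. Refine them to composition series $F_0,\ldots,F_{m+2}$, which are complete flags of $W$. An operator preserving these submodules acts in the same way on both copies of $A$ and commutes with right multiplication. It is therefore left multiplication by an element of $A$, which lies in $J$ if the operator is nilpotent. So
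$$J\cong\fkn(F_0)\cap\cdots\cap\fkn(F_{m+2}).$$

Take $m+3$ copies of $W$, numbered $0,\ldots,m+2$, and give copy $i$ the flag $F_i$. Concatenating these flags in the two orders
$$1,2,\ldots,m+2,0\qquad\text{and}\qquad m+2,\ldots,2,1,0$$
gives complete flags $F$ and $F'$ of the direct sum, which has dimension $n/2$. By (\ref{Star}) with $w$ the identity, $\fkn_n\cong\fkn(F)*\fkn(F')$ reduces to
$$\fkn(F)\cap\fkn(F')=\big(\fkn(F_1)\oplus\cdots\oplus\fkn(F_{m+2})\big)*\fkn(F_0).$$
Apply (\ref{Star}) again, with $w:W^{m+2}\rightarrow W$ the sum map. The condition $Yw\in wJ_1$ now says that $Y\in\fkn(F_i)$ for all $i\geq 1$, so the result is $J$.
\end{proof}

A \emph{weak orbit correspondence} for an algebra group is a bijection $O\mapsto\chi_O$ from coadjoint orbits to irreducible characters such that
\begin{enumerate}
\item[(i)] $\chi_O(1)^2=|O|$,
\item[(ii)] if $f\in O$ and $\fkh$ is a subalgebra with $f(\fkh^2)=0$, then the restriction of $\chi_O$ to $1+\fkh$ contains $\theta_f$.
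\end{enumerate}
Whenever the Kirillov functions are characters, they give such a correspondence. The definition itself requires no character formula and places no restriction on the field of values.

\begin{corollary}\label{NoRepair}\hfill
\begin{enumerate}
\item[(a)] For each $q$ and all sufficiently large $n$, the group $\UT_n(q)$ has no weak orbit correspondence.
\item[(b)] For even $q$ and $n\geq 80$, the group $\UT_n(q)$ has an irreducible character with Frobenius--Schur indicator $-1$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) We first show that a weak orbit correspondence passes from $J$ to $\fkc$ when $J$ reduces to $\fkc$ by means of $f$. By Proposition \ref{Reduction}(c), an orbit $O$ that meets $f+\fkl_1^\circ$ does so in a single $S$-orbit, of size $|O|/N$. Let $f'\in f+\fkl_1^\circ$. By parts (a) and (b) of that proposition, the $L$-orbit of $f'$ lies in $f'+\fks_1^\circ$ and has size
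$$|\fkl_1|/|\fkl_1\cap\rad(\omega_{f'})|=|J/\fks_1|=N.$$
So it equals $f'+\fks_1^\circ$. Restriction to $\fkc$ therefore matches the orbits $O$ meeting $f+\fkl_1^\circ$ with the coadjoint orbits $O'$ of $C$, and $|O|=N^2|O'|$.

By (ii) with $\fkh=\fkl_1$, the module $M$ of such a $\chi_O$ has $e_fM\neq 0$. Assign to $O'$ the character of $C$ on $e_fM$. This map is injective, so it is bijective, and it satisfies (i). To obtain (ii) for a subalgebra $\fkh\subseteq\fkc$, apply (ii) in $J$ to $\fkl_1\oplus\fkh$. The resulting eigenvector lies in $e_fM$, as required.

A weak orbit correspondence also passes to a quotient $J/I$, by applying (ii) to subalgebras containing $I$ and functionals vanishing on $I$. In particular, it passes from $\fkn_{n+1}$ to $\fkn_n$.

Finally, let $J$ be the augmentation ideal of $\FF_q\Gamma$, where $\Gamma$ is a finite $p$-group with nontrivial Bogomolov multiplier. By \cite{GJJ}, the group $1+J$ has more linear characters than fixed points on $J^*$. No bijection for $1+J$ satisfies (i), and the claim follows from Theorem \ref{Universal}.

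(b) Choose an $\FF_q$-bilinear form $\beta$ on $\FF_{q^2}$ with $\beta(v,v)=v^{q+1}$. Let $J=\FF_{q^2}\oplus\FF_q$, with product $(v,c)(v',c')=(0,\beta(v,v'))$. Since $q$ is even, the commutator form of $J$ is the polar form of the norm, which is nondegenerate. So $1+J$ has an irreducible character $\chi$ that equals $q\vartheta$ on the center and vanishes elsewhere. Its indicator is
$$\frac{1}{q^3}\sum_{g\in 1+J}\chi(g^2)=\frac1q\sum_{v\in\FF_{q^2}}\vartheta(v^{q+1})=\frac{1-(q+1)}{q}=-1.$$
Here $d=3$, $m=2$ and $\QQ(\zeta_p)=\QQ$. By Theorem \ref{Universal}, the real group algebra of $\UT_{80}(q)$ has a quaternionic factor. For larger $n$, inflate.
\end{proof}

\section{Appendix}

\subsection{Open problems}

The results above leave the following questions unanswered.
\begin{itemize}
\item Is the number of irreducible characters of $\UT_n(q)$ of degree $q^e$ always equal to the number of coadjoint orbits of size $q^{2e}$? Theorem \ref{Main} proves this for $n\leq 6p$. Corollary \ref{NoRepair} rules out a bijection that also satisfies (ii), but the total numbers could still agree.
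\item What is the smallest $n$ for which $\UT_n(2)$ has a character with indicator $-1$? It lies between $13$ and $80$.
\item What is the exact range of the orbit method for the maximal unipotent subgroups of the other groups of Lie type?
\end{itemize}

\end{document}
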